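\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sM}{\mathscr{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Div}{div}

\title[Corners of every codimension]{The positive mass theorem for
manifolds with corners of every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the positive mass theorem, with rigidity, for piecewise smooth
metrics in all dimensions and without a spin assumption. No condition is
needed on faces of codimension three or more. More generally, the corners
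and edges may accumulate on an arbitrary singular set. We give a sharp
lower bound for the mass in terms of the measure of this set in
codimension $3-2/n$, and show that equality holds only for Euclidean space
and the Schwarzschild metrics of negative mass.
\end{abstract}

\maketitle

\section{Introduction}
A complete asymptotically flat manifold of non-negative scalar curvature
has positive ADM mass, unless it is Euclidean space. This is the positive
mass theorem of Schoen-Yau~\cite{SY79} and Witten~\cite{Wit81}. A proof in
all dimensions without a spin assumption was recently given by
Brendle-Wang~\cite{BW26}, following Bi-Hao-He-Shi-Zhu~\cite{BHHSZ}.

Many applications involve metrics obtained by cutting and pasting. In the
simplest case $g$ is a complete Lipschitz metric which is $C^{2,\alpha}$ on
each side of a compact hypersurface $\Sigma$. Write $H_-$ and $H_+$ for the
mean curvatures of $\Sigma$ measured from the inside and the outside, with
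the normal pointing towards infinity.

\begin{thm}[Miao~\cite{Miao02}, McFeron-Sz\'ekelyhidi~\cite{MS12}]
\label{thm:MS}
Let $g$ be such a metric, on a manifold where the smooth positive mass
theorem is valid. If $g$ is asymptotically flat, $R(g)\geq0$ off $\Sigma$,
and $H_-\geq H_+$, then $m(g)\geq0$. If $m(g)=0$, then $g$ is the pullback
of the Euclidean metric by a $C^{1,\alpha}$ diffeomorphism.
\end{thm}

Miao proved the inequality, and the zero mass case in dimension 3 (see also
Shi-Tam~\cite{ST02} for spin manifolds). McFeron and Sz\'ekelyhidi settled
the zero mass case in general using the Ricci flow.

In this paper we allow any number of pieces, meeting along faces of any
codimension. Take a collection of \emph{cells} of dimension $n\geq3$, each
with a metric that is smooth up to its boundary. One cell is an
asymptotically flat end with smoothly triangulated boundary, and the others
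are simplices. Glue the $(n-1)$-dimensional faces in pairs by simplicial
isometries, so that the simplices form a locally finite simplicial complex.
If the result $X$ is connected, we call it a \emph{piecewise smooth space}.
It need not be a topological manifold, and it may have other ends.

\begin{thm}\label{thm:piecewise}
Let $X$ be a piecewise smooth space. Suppose that
\begin{enumerate}
\item the scalar curvature of each cell is non-negative,
\item along each face of codimension one, the outward mean curvatures of
the two adjacent cells have non-negative sum,
\item along each face of codimension two, the dihedral angles add up to at
most $2\pi$.
\end{enumerate}
Then the mass of $X$ is non-negative. It is zero only if $X$ is isometric
to $\mathbf{R}^n$.
\end{thm}

This is a special case of our main theorem, in which the faces of higher
codimension are replaced by an arbitrary singular set. Let $g$ be a possibly
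incomplete metric with corners and edges on a connected manifold $M$, in
the sense of Definition~\ref{defn:edge}. This class contains the locally
Lipschitz metrics, and also allows cone singularities in codimension two.
Let $\overline M$ be the metric completion and $Z=\overline M\setminus M$.
With $\omega$ denoting the area of the unit sphere in $\mathbf{R}^n$, set
\begin{equation}\label{eq:mu}
\mu(g)=\frac{3-2/n}{\omega}\,\sup_{K}\,\lim_{\delta\to0}\,\inf
\sum_i\frac{\Vol\{x\in M:\dist(x,Z_i)<r_i\}}{r_i^{3-2/n}}.
\end{equation}
Here $K$ runs over the compact subsets of $Z$, and the infimum is over
finite decompositions $K=\bigcup Z_i$ and radii $0<r_i<\delta$. Thus $\mu$
is an intrinsic Hausdorff-type measure of $Z$ in codimension $3-2/n$.

\begin{thm}\label{thm:main}
Let $g$ be a metric with corners and edges on $M^n$, $n\geq3$, with an
asymptotically flat end, and suppose that $\overline M$ is locally compact.
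Assume that the cone angles are at most $2\pi$, and that away from the
edges the scalar curvature is a non-negative distribution. Then
\begin{equation}\label{eq:main}
m(g)\geq-\frac{2}{n^2}\,\mu(g)^{\frac{n}{n-1}}.
\end{equation}
If equality holds and $\mu(g)=0$, then $\overline M$ is isometric to
$\mathbf{R}^n$. If equality holds and $\mu(g)>0$, then $\overline M$ is
isometric to the completion of the Schwarzschild space of mass $m(g)<0$.
\end{thm}

The Schwarzschild metric $(1-2m\rho^{2-n})^{-1}d\rho^2+\rho^2g_{S^{n-1}}$
with $m<0$ does give equality. In this case $Z$ is a point, and the sphere
at a small distance $s$ from it has area asymptotic to
$\omega(n^2|m|/2)^{(n-1)/n}s^{2-2/n}$. So both the codimension and the
constant in \eqref{eq:main} are optimal. The angle condition cannot be
dropped, as the double cover of $\mathbf{R}^n$ branched along a round
$S^{n-2}$ shows. Theorem~\ref{thm:MS} is contained in the case where there
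are no edges and $Z$ is empty.

The closest earlier results treat the different kinds of singularity
largely separately. Corners are covered by the theory of distributional
scalar curvature for continuous Sobolev metrics, due to
Lee-LeFloch~\cite{LL15}, Jiang-Sheng-Zhang~\cite{JSZ22} and
Lee-Litzinger-Simon~\cite{LLS26}. Li-Mantoulidis~\cite{LM19} proved the
positive mass theorem for edges along a closed submanifold, and in
dimension 3 they allowed edges to meet. Dai-Sun-Wang~\cite{DSW24} treated
isolated conical points. Khuri-Wang-Wang~\cite{KWW26} considered metrics
that are uniformly equivalent to a smooth metric, and smooth off a compact
set $S$. They obtained $m\geq0$ if $\dim S<n-3+2/n$, and rigidity if the
Minkowski dimension of $S$ is at most $n-3+1/(n-1)$. In their setting
$\mu(g)\leq C\cH^{n-3+2/n}(S)=0$. In Theorem~\ref{thm:main} corners and
edges may run into $Z$, and no background metric or Sobolev inequality is
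assumed there. We do not cover all metrics in $C^0\cap W^{1,n}$, or the
merely continuous metrics studied in \cite{BG26,MY26}.

The spaces in Theorem~\ref{thm:piecewise} cannot in general be smoothed,
since they need not be manifolds. We therefore smooth the corners and edges
only away from $Z$, by a method modelled on \cite{Miao02,LM19}. We then cut
off $Z$ along a hypersurface with controlled $\int H_+^{2-2/n}$, where from
now on a subscript $+$ denotes the positive part. The hypersurface comes
from Gromov's $\mu$-bubbles~\cite{Gro23}, in the spirit of the shielding
theorem of Lesourd-Unger-Yau~\cite{LUY24}. Finally we make a harmonic
conformal change and apply the Riemannian Penrose inequality. This last
idea is from Bray's theory of zero area singularities (see
Bray-Jauregui~\cite{BJ13} and Jauregui~\cite{Jau12}), where it depends on a
conjecture in conformal geometry. We use a fixed point argument in place of
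that conjecture. For $n\geq8$ the Penrose inequality is quoted from the
preprint of Bi-Zhu~\cite{BZ26}.

In the zero mass case the difficulty is to pass from Ricci-flat to flat,
since the Bochner formula and volume comparison are not available near $Z$.
We cut along a distant minimal hypersurface and show that the side not
containing $Z$ is flat.

Section~\ref{sec:prelim} contains the definitions and the results we quote.
We smooth the corners and edges in Section~\ref{sec:smooth}, bound the mass
of a manifold with boundary in Section~\ref{sec:exterior}, and construct the
enclosing hypersurfaces in Section~\ref{sec:enclose}.
Theorems~\ref{thm:piecewise} and~\ref{thm:main} are proved in
Section~\ref{sec:main}. The Appendix constructs coordinates on a piecewise
smooth space.

\section{Preliminaries}\label{sec:prelim}
Throughout we write
\[ p=\frac{2(n-1)}{n-2},\qquad q=\frac{2(n-1)}{n},\qquad
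c_n=2(n-1)\omega, \]
so that $1/p+1/q=1$ and $q+1=3-2/n$.

\subsection{The ADM mass}
An \emph{asymptotically flat end} is a closed domain $E\subset M$,
identified with $\{|x|\geq R_0\}\subset\mathbf{R}^n$, on which $g$ is
$C^2$, the scalar curvature is integrable, and
$\partial^k(g_{ij}-\delta_{ij})=O(|x|^{-\tau-k})$ for $k\leq2$ and some
$\tau>(n-2)/2$. Its mass
\[ m(g)=\frac1{c_n}\lim_{r\to\infty}\int_{|x|=r}(g_{ij,j}-g_{jj,i})\,dS^i \]
is independent of the coordinates~\cite{Bar86}. We call $g$
\emph{harmonically flat} if near infinity it is scalar-flat and conformal
to $\delta_{ij}$.

An \emph{exterior region} is a closed connected domain $N\subset M$ with
smooth boundary, which contains a neighbourhood of infinity in $E$, and for
which $N\setminus E$ is relatively compact. The mean curvature of
$\partial N$ is $H=\Div\nu$, where $\nu$ points into $N$. Let $D(M)$ be the
space of $v\in H^1_{loc}(M)$ with $\nabla v\in L^2(M)$ and
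$v\in L^{2n/(n-2)}$ near infinity in $E$, and define $D(N)$ likewise. The
Sobolev and Poincar\'e inequalities give
\begin{equation}\label{eq:sob}
\|v\|_{L^{2n/(n-2)}(N)}\leq C_N\|\nabla v\|_{L^2(N)}
\quad\text{for }v\in D(N).
\end{equation}
Hence $D(M)$ is a Hilbert space with the norm $\|\nabla v\|_{L^2}$.

If $w>0$ is harmonic near infinity and tends to 1, let $-(n-2)\omega\,a(w)$
be its outward flux through large spheres. For $\tilde g=w^{4/(n-2)}g$ we
have
\begin{equation}\label{eq:conf}
\begin{gathered}
m(\tilde g)=m(g)+2a(w),\qquad d\tilde A=w^p\,dA,\\
\tilde H=w^{-n/(n-2)}(Hw+p\,\partial_\nu w).
\end{gathered}
\end{equation}

Fix a cutoff function $\zeta$, equal to 1 on $[0,1]$ and to 0 on
$[2,\infty)$. For large $\lambda$ let $g_\lambda$ be obtained by replacing
$g$ on $E$ with $\delta+\zeta(|x|/\lambda)(g-\delta)$. Since the scalar
curvature is $\partial_i(g_{ij,j}-g_{jj,i})+O(|x|^{-2\tau-2})$, the
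divergence theorem gives
\begin{equation}\label{eq:cutoff}
\lim_{\lambda\to\infty}\int_{|x|\geq\lambda}R(g_\lambda)\,dV=-c_nm(g).
\end{equation}

\subsection{Metrics with corners and edges}
In a coordinate chart, for $0<\gamma<1$, let
\[ [V]_\gamma^2=\sup s^{2-n-2\gamma}\int_{B_s}|V|^2,\qquad
\|f\|_\gamma=\sup|f|+[\nabla f]_\gamma, \]
where the first supremum is over balls of radius $s\leq1$. A function is
\emph{of class $\sM$} if near each point $\|f\|_\gamma<\infty$ for some
$\gamma>0$. It is then $C^\gamma$ there, by Morrey's lemma. The class $\sM$
contains $W^{1,s}_{loc}$ for all $s>n$. Metrics satisfying conditions of
this type were studied by Lee-Liu~\cite{LeeLiu}. For a distribution $T$ we
set
\[ \|T\|^*_\gamma=\inf\Big\{[V]_\gamma+\sup s^{2-n-\gamma}\int_{B_s}|F|
\ :\ T=\Div V+F\Big\}. \]
On compact subsets of $M$ we use a finite atlas. From
$fT=\Div(fV)+fF-V\cdot\nabla f$ we get
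\begin{equation}\label{eq:product}
\|fT\|_\gamma^*\leq C\|f\|_{\gamma'}\|T\|^*_\gamma
\quad\text{for any }\gamma,\gamma'\in(0,1).
\end{equation}

The density $\cR(g)=R(g)\,dV$ has the form $\Div V+F$, with $V$ linear and
$F$ quadratic in $\partial g$. It is therefore a distribution for
$g\in C^0\cap H^1$, and the map $g\mapsto\cR(g)$ is smooth from
$\|\cdot\|_\gamma$ to $\|\cdot\|^*_\gamma$. If $g$ is a Lipschitz metric
with a corner along a hypersurface, then the singular part of $\cR(g)$ is
twice the sum of the two outward mean curvatures, times the area measure
(see \cite{LL15}). So the curvature hypotheses of Theorem~\ref{thm:MS} say
that $\cR(g)\geq0$.

Let $\Gamma\subset M\setminus E$ be a properly embedded submanifold of
codimension two, possibly empty. Identify a neighbourhood of $\Gamma$ with
a neighbourhood of the zero section in a Euclidean plane bundle. Locally we
then have coordinates $y^a$ on $\Gamma$ and polar coordinates
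$(r,\vartheta)$ on the fibres.

\begin{defn}\label{defn:edge}
A metric with corners and edges is a metric $g$ of class $\sM$ on
$M\setminus\Gamma$, whose matrix in the frame
$\partial_{y^a},\partial_r,r^{-1}\partial_\vartheta$ extends across $\Gamma$
as a positive definite matrix of class $\sM$, and at $r=0$ is the matrix of
\[ g_\Gamma(y)+A(y)^2dr^2+B(y)^2r^2d\vartheta^2 \]
for a metric $g_\Gamma$ and positive functions $A,B$ on $\Gamma$. The cone
angle at $y$ is $2\pi B(y)/A(y)$. We call $g$ admissible if it has an
asymptotically flat end, $\cR(g)\geq0$ on $M\setminus\Gamma$, and $B\leq A$
on $\Gamma$.
\end{defn}

For example we may add to a model cone metric any error $k$ with
$|k|+r|\nabla k|=O(r^\gamma)$, $\gamma>0$. The next lemma is proved in the
Appendix.

\begin{lem}\label{lem:coords}
Let $X$ be a piecewise smooth space, $M$ the complement of its faces of
codimension at least three, and $\Gamma$ the union of the open faces of
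codimension two. For a suitable smooth structure on $M$, the metric is a
metric with corners and edges, and is locally Lipschitz and piecewise
smooth off $\Gamma$. The cone angle is the sum of the dihedral angles.
\end{lem}

\subsection{Conformal changes}
Fix a compact set $K\subset M$ with a compact neighbourhood $K'$. We
consider distributions $T=T'+T''$, where $T'$ is supported in $K$, and
$T''$ is supported in an annulus
$\mathcal A_\lambda=\{\lambda/2\leq|x|\leq3\lambda\}$ far from $K'$. Set
\[ \|T\|=\|T'\|_\gamma^*
+\lambda^{(n-2)/2}\|\lambda^2T''(\lambda\,\cdot)\|^*_\gamma. \]
If $T''$ is a function of size $O(\lambda^{-\tau-2})$, or a density of size
$O(\lambda^{-\tau-1})$ on a hyperplane, then the second term is
$O(\lambda^{(n-2)/2-\tau})$, which tends to zero.

\begin{lem}\label{lem:conformal}
Let $g$ be a metric with corners and edges and an asymptotically flat end.
If $\gamma$ and then $\|T\|$ are small enough, there is a function $w$ of
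class $\sM$ with $\sup_M|w-1|+\|w-1\|_{\gamma,K}\leq C\|T\|$, such that
$\tilde g=w^{4/(n-2)}g$ satisfies
\[ \begin{gathered}
\cR(\tilde g)=w^2(\cR(g)-T)\quad\text{on }M\setminus\Gamma,\\
\big|c_nm(g)-c_nm(\tilde g)-\langle T,1\rangle\big|\leq C\|T\|^2.
\end{gathered} \]
The constants depend on $(M,g)$ only through the bi-Lipschitz constants of
$g$ in the charts on $K'$ and $E$, and the constant in
\begin{equation}\label{eq:poincare}
\|v\|_{L^2(K')}\leq C\|\nabla v\|_{L^2(M)}\quad\text{for }v\in D(M).
\end{equation}
\end{lem}
\begin{proof}
If $F$ has compact support and $\int_{B_s}|F|\leq s^{n-2+\gamma}$ for all
balls, then its Newtonian potential $\phi$ is $C^\gamma$, and
$[\nabla\phi]_\gamma\leq C$ by Caccioppoli's inequality. So locally we may
write $T=\Div V$ with $[V]_\gamma$ controlled. Using \eqref{eq:poincare},
and \eqref{eq:sob} on $E$, we get
$|\langle T,v\rangle|\leq C\|T\|\,\|\nabla v\|_{L^2}$ on $D(M)$. Hence there
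is a unique $v=\mathcal GT\in D(M)$ with
\[ 2p\int_M\langle\nabla v,\nabla\phi\rangle\,dV=-\langle T,\phi\rangle
\quad\text{for all }\phi\in D(M), \]
and $\|\nabla v\|_{L^2}\leq C\|T\|$. For $\gamma$ below the De Giorgi-Nash
exponent, the interior Dirichlet growth estimate
\cite[Chapter 5]{Mor66} gives $\|v\|_\gamma\leq C\|T\|$ near $K$, and also
near $\mathcal A_\lambda$ after rescaling. Testing with
$(\pm v-C\|T\|)_+$ shows that $|v|\leq C\|T\|$ on all of $M$.

By \eqref{eq:product} we can now solve $w=1+\mathcal G(wT)$ by iteration.
The solution is harmonic off the support of $T$, so it is of class $\sM$
everywhere. The first assertion follows from
$\cR(\tilde g)=w^2\cR(g)-2p\,w\Delta w\,dV$, which holds in $C^0\cap H^1$ by
approximation. Testing with a function equal to 1 except far out in $E$
gives $2c_na(w)=-\langle T,w\rangle$. The second assertion follows from
\eqref{eq:conf}, since $|\langle T,w-1\rangle|\leq C\|T\|^2$.
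\end{proof}

These estimates are bi-Lipschitz invariant, so $\mathcal A_\lambda$ may be
taken in any bi-Lipschitz chart at infinity.

\subsection{Minimizing hypersurfaces}\label{sec:gmt}
Let the metric and a function $h$ be smooth. Suppose that $\Omega$
minimizes $|\partial\Omega|+\int_\Omega h$ among subsets of a smooth closed
domain $N$, where the perimeter $|\partial\Omega|$ includes the part on
$\partial N$. We always take the closed representative of $\Omega$. The
following facts are local and standard (see~\cite{Mag12}).
\begin{enumerate}
\item[(a)] In small balls $B_s$ centred on $\partial\Omega$, both $\Omega$
and its complement have volume at least $cs^n$, and the perimeter is at
least $cs^{n-1}$. For $h=0$ the constant only depends on bi-Lipschitz
bounds. For sets with uniform estimates of this kind, $L^1$ convergence
implies Hausdorff convergence, and the perimeter is
$\cH^{n-1}(\partial\Omega)$.
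\item[(b)] In the interior of $N$, the boundary is smooth with $H=h$
outside a closed set of dimension at most $n-8$. Points at which it is
touched by a ball contained in $\Omega$ are regular.
\item[(c)] If $H_{\partial N}(y)<h(y)$ at $y\in\partial N$, then
$y\notin\Omega$.
\end{enumerate}
For (c), let $f=\dist(\cdot,\partial N)+\epsilon\dist(\cdot,y)^2$, so that
$\Div(\nabla f/|\nabla f|)<h$ near $y$. By the divergence theorem, removing
$\Omega\cap\{f<t\}$ lowers the functional for small $t$, unless this set is
null.

Let $\Omega$ be a closed set in the interior of an exterior region,
containing a neighbourhood of infinity. We call $\partial\Omega$ a
\emph{horizon} if it is locally perimeter minimizing, and every essentially
smaller set containing a neighbourhood of infinity has strictly larger
perimeter.

\begin{thm}[Bray~\cite{Bray01}, Bray-Lee~\cite{BL09}, Bi-Zhu~\cite{BZ26}]
\label{thm:penrose}
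If a smooth harmonically flat metric with $R\geq0$ on an exterior region
has a horizon of area $\omega\ell^p$, then $m\geq\ell^2/2$.
\end{thm}

The three references cover $n=3$, $n\leq7$ and all $n$ respectively. The
last one allows the horizon to be singular.

\section{Corners and edges can be smoothed}\label{sec:smooth}
Suppose that $\|U\|_\gamma<\infty$ near a point of $\Gamma$. Covering a
tube by balls of radius $t\leq s$, we find
\begin{equation}\label{eq:tube}
\int_{B_s\cap\{r<t\}}|\nabla U|^2\leq Cs^{n-2}t^{2\gamma},\qquad
\int_{B_s\cap\{t/2<r<t\}}\frac{|\nabla U|}{r}\leq Cs^{n-2}t^{\gamma}.
\end{equation}

\begin{lem}\label{lem:remove}
If the cone angle is $2\pi$ on an open part of $\Gamma$, then $g$ is of
class $\sM$ across that part. A smooth lower bound for $\cR(g)$ that holds
off $\Gamma$ also holds across it.
\end{lem}
\begin{proof}
Write $g=g_{ab}dy^ady^b+g_{rr}(dr^2+r^2d\vartheta^2)+k$. The first two
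terms are of class $\sM$. The frame components of $k$ are of class $\sM$
and vanish on $\Gamma$, so passing to Cartesian components only adds
$O(r^{\gamma-1})$ to their derivatives. This proves the first claim. For
the second, multiply a test function by $1-\zeta(r/t)$. The term in which
the cutoff is differentiated is $O(t^\gamma)$ by \eqref{eq:tube}, so we can
let $t\to0$.
\end{proof}

Next we open up the cone angle. Fix a smooth concave function $\eta$ on
$[0,\infty)$ with $\eta(t)=t$ for $t\leq1/2$, $\eta''<0$ on $[1,2]$, and
$\eta$ constant for $t\geq3$. Let $\chi:M\to[0,1]$ be smooth with compact
support in the tubular neighbourhood. Define the non-negative density
\[ P_\epsilon=-2\,\Big(\chi\,\frac{A-B}{A}\Big)\Big|_\Gamma\;
\epsilon^{-1}\eta''(r/\epsilon)\;dV_\Gamma\,dr\,d\vartheta. \]

\begin{lem}\label{lem:open}
Let $g$ be admissible. There is a $\gamma>0$ such that for small $\epsilon$
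there are admissible metrics $g^\epsilon$, with cone angle $2\pi$ wherever
$\chi=1$, satisfying
\[ \begin{gathered}
(1-C\epsilon^\gamma)g\leq g^\epsilon\leq
\big(1+C\epsilon^\gamma+C\chi\min\{1,\epsilon/r\}\big)g,\\
\cR(g^\epsilon)\geq(1-C\epsilon^\gamma)(\cR(g)+P_\epsilon)
\quad\text{on }M\setminus\Gamma,\\
|m(g^\epsilon)-m(g)|\leq C\epsilon^\gamma.
\end{gathered} \]
\end{lem}
\begin{proof}
Extend $A,B$ off $\Gamma$ by $A=|\partial_r|$ and
$B=|\partial_\vartheta|/r$, and let $\kappa=\chi(A-B)_+$. A metric
connection on the plane bundle gives a globally defined tensor
$\Theta=r^2(d\vartheta+\alpha_a(y)dy^a)^2$. With
$\sigma(r)=\epsilon\eta(r/\epsilon)/r$, put
\[ \hat g=g+\big((B+\kappa\sigma)^2-B^2\big)\Theta. \]
Then $g\leq\hat g\leq g+A^2\Theta$, and on $\Gamma$ the function $B$ is
replaced by $B+\chi(A-B)$. The triple
$\mathbf s=(\sigma,r\sigma',r^2\sigma'')$ satisfies
$|\mathbf s|\leq C\min\{1,\epsilon/r\}$.

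Let $U$ be the list consisting of $\kappa$ and the frame components of $g$
and $\Theta$. Choose $\gamma$ with $\|U\|_{2\gamma}<\infty$ near the support
of $\chi$. The frame components of $\hat g$ are smooth functions of
$(U,\sigma)$, and the structure functions of the frame are constant
multiples of $1/r$. So off $\Gamma$, relative to the Euclidean volume form
of the chart,
\[ \cR(\hat g)=\Div(Q_0\nabla U)+Q_1(\nabla U,\nabla U)
+r^{-1}Q_2\nabla U+r^{-2}Q_3, \]
where the frame components of the $Q_i$ are smooth functions of
$(U,\mathbf s)$. Setting $\mathbf s=0$ gives $\cR(g)$.

The last term is the curvature of the metric obtained by freezing $U$.
Freezing it at its value $U_0$ at the point $y\in\Gamma$ gives the product
of a flat metric with $A^2dr^2+f^2d\vartheta^2$, where
$f=Br+\kappa\epsilon\eta(r/\epsilon)$. This has scalar curvature
$-2f''/(A^2f)$. Thus $r^{-2}Q_3(U_0,\mathbf s)=P_\epsilon$ and
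$Q_3(U_0,0)=0$. Moreover
\[ |Q_3(U,\mathbf s)-Q_3(U,0)-Q_3(U_0,\mathbf s)+Q_3(U_0,0)|
\leq Cr^{2\gamma}|\mathbf s|. \]
Since $|\mathbf s|\leq C(\epsilon/r)^\gamma$, it follows that
$\cR(\hat g)-\cR(g)-P_\epsilon=\Div V+F$ off $\Gamma$, where
\[ |V|\leq C(\epsilon/r)^\gamma|\nabla U|,\qquad
|F|\leq C(\epsilon/r)^\gamma
\big(|\nabla U|^2+r^{-1}|\nabla U|+r^{2\gamma-2}\big). \]
Patching these expressions with a partition of unity defines a distribution
$T$ on $M$, supported in a fixed compact set. Summing \eqref{eq:tube} over
dyadic values of $t$ gives $\|T\|_\gamma^*\leq C\epsilon^\gamma$. The
metrics $\hat g$ are uniformly equivalent to $g$. After decreasing
$\gamma$, Lemma~\ref{lem:conformal} applied to $\hat g$ and $T$ produces
$g^\epsilon$.
\end{proof}

\begin{lem}\label{lem:smooth}
Let $g$ be admissible and $N$ an exterior region. Let $P\geq0$ be a smooth
density with compact support in $M\setminus\Gamma$ such that $\cR(g)\geq P$.
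Then there are smooth harmonically flat metrics $g_j$ on $N$, converging to
$g$ almost everywhere, with
\[ \cR(g_j)\geq P/2,\qquad m(g_j)\to m(g),\qquad
(1-o(1))g\leq g_j\leq Cg. \]
On any given subregion and for large $j$, the constant $C$ only depends on
bi-Lipschitz bounds for $g$ there. If $\Gamma$ is empty, then $g_j\to g$
uniformly, and near each point also in a norm $\|\cdot\|_\gamma$, with
$\gamma$ independent of $N$.
\end{lem}
\begin{proof}
We make three approximations and take a diagonal sequence.

First apply Lemma~\ref{lem:open} with $\chi=1$ near $N\cap\Gamma$. By
Lemma~\ref{lem:remove} we can then replace $M$ by a neighbourhood of $N$
and assume that there are no edges. This is the only step that is not
uniformly small, and the claim about $C$ comes from
$\hat g\leq g+A^2\Theta$.

Second, apply Lemma~\ref{lem:conformal} to $g_\lambda$, with $T$ the
restriction of $\cR(g_\lambda)$ to $\{|x|\geq\lambda\}$. The resulting
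metrics are harmonically flat, and by \eqref{eq:cutoff} their masses tend
to $m(g)$ as $\lambda\to\infty$. So we can assume that $g$ is harmonically
flat, and that $S=\cR(g)-\frac34P\geq0$.

Third, mollify $g$ and $S$ using a partition of unity, leaving $g$
unchanged near infinity. We get $g'$ and $S'\geq0$ which are smooth near
$N$. Mollifications are bounded in our norms, and the corresponding terms
converge in $C^0$, $L^2$ or $L^1$. They therefore converge in our norms once
$\gamma$ is decreased. So $T=\cR(g')-S'-\frac34P$, cut off outside a
neighbourhood of $N$, tends to zero in $\|\cdot\|_\gamma^*$. Apply
Lemma~\ref{lem:conformal} to $g'$ and $T$. The factor $w$ is smooth on $N$.
For the last assertion, note that by \eqref{eq:product} and the interior
estimate, the exponent in which $w\to1$ near a point only depends on $g$
near that point.
\end{proof}

\section{The mass of an exterior region}\label{sec:exterior}
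In this section $g$ is a smooth harmonically flat metric with $R\geq0$ on
an exterior region $N$. Nothing is assumed about $\Sigma=\partial N$. Let
\[ Y(N,g)=\frac1{n-1}\Big(\frac1\omega\int_\Sigma H_+^q\,dA\Big)^{1/q}. \]

\begin{lem}\label{lem:horizon}
Suppose that $\Sigma\neq\emptyset$ and $Y>Y(N,g)$. There is a smooth
harmonic function $u\geq1$ on $N$, tending to 1 at infinity, such that
$u^{4/(n-2)}g$ has a horizon whose area $\omega\ell^p$ satisfies
$2a(u)\leq Y\ell$.
\end{lem}
\begin{proof}
Choose a smooth $h>H_+$ on $\Sigma$ such that the number $Y_h$, defined
like $Y(N,g)$ with $h$ in place of $H_+$, is less than $Y$. For smooth
$\psi\geq0$ on $\Sigma$, let $u$ be the harmonic function with
$-\partial_\nu u=\psi$ and $u\to1$ at infinity. Then $u\geq1$, and $a=a(u)$
satisfies $(n-2)\omega a=\int_\Sigma\psi$. Write $\Lambda=\sup u$. The usual
estimates for the Neumann problem, and the positivity of its Green's
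function, give
\begin{equation}\label{eq:neumann}
\begin{gathered}
\|u-1\|_{C^\alpha(N)}\leq C\|\psi\|_{L^n(\Sigma)},\qquad
u-1\leq C\Lambda|x|^{2-n}\ \text{ near infinity},\\
u\geq1+a/C\quad\text{within distance 2 of }\Sigma.
\end{gathered}
\end{equation}

We minimize $\int_{\partial\Omega}u^p$ among sets $\Omega\subset N$
containing a neighbourhood of infinity. Large coordinate spheres are mean
convex for $u^{4/(n-2)}g$, so minimizers exist, and their boundaries lie in
a compact set depending only on a bound for $\Lambda$. The family of
minimizers is compact, and closed under unions and intersections. It
therefore has a smallest member $\Omega^-$ and a largest member $\Omega^+$.
We will choose $\psi$ large enough to push $\Omega^-$ off $\Sigma$, but
supported near $\Omega^+$.

Let $\epsilon\in(0,1)$ and $L>0$. Take a smooth partition of unity
$\zeta_1,\ldots,\zeta_k$ on $\Sigma$ whose supports $K_i$ have diameter at
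most $\epsilon$. For $t\in[0,L]^k$ let $u_t$ and $\Omega_t^\pm$ correspond
to $\psi=\sum t_i\zeta_i$, and define
\[ F_i^\pm(t)=\Big(1-\frac{\dist(K_i,\Omega_t^\pm)}{\epsilon}\Big)_+
\min\Big\{L,\ \max_{K_i}\frac{hu_t}{p}\Big\}. \]
If $t_j\to t$, then minimizers for $t_j$ subconverge in the Hausdorff sense
to a minimizer for $t$, which lies between $\Omega_t^-$ and $\Omega_t^+$.
So the set-valued map $t\mapsto\prod_i[F_i^-(t),F_i^+(t)]$ has closed graph.
By Kakutani's theorem there is a $t$ with $F_i^-(t)\leq t_i\leq F_i^+(t)$
for all $i$. We fix this $t$ and drop it from the notation.

We claim that $\Lambda\leq\Lambda_0$, independently of $\epsilon$ and $L$.
We can assume that $\psi\neq0$. Since $\psi\leq C\Lambda$, the first
estimate in \eqref{eq:neumann} gives
$\Lambda\leq1+C\Lambda^{1-1/n}a^{1/n}$. Hence $\Lambda\leq C(1+a)$, and
$u\geq\Lambda/C$ within distance 2 of $\Sigma$. Some $F_i^+$ is positive,
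so $\partial\Omega^+$ comes within distance $\epsilon$ of $\Sigma$. By the
density estimate, the least area is at least $\Lambda^p/C$. On the other
hand $u\leq C$ on the coordinate sphere of radius $C\Lambda^{1/(n-2)}$, so
the least area is at most $C\Lambda^{p/2}$. This proves the claim. From now
on we take $L>\Lambda_0\max h/p$.

Suppose that $y\in\Omega^-\cap\Sigma$. Then $t_i\geq h(y)u(y)/p$ whenever
$y\in K_i$, so $p\psi(y)>H(y)u(y)$. By \eqref{eq:conf}, the mean curvature
of $\Sigma$ in the conformal metric is negative at $y$. This contradicts
(c) in Section~\ref{sec:gmt}. So $\Omega^-$ misses $\Sigma$, and
$\partial\Omega^-$ is a horizon. Its area $\omega\ell^p$ is also that of
$\partial\Omega^+$.

Finally let $\epsilon\to0$. Along a subsequence $u\to u_0$ uniformly,
$\ell\to\ell_0>0$, and $\Omega^+\to\Omega_0$ in $L^1$ and in the Hausdorff
sense. The density estimates pass to the limit, and by lower semicontinuity
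of the perimeter
\[ \int_{\Omega_0\cap\Sigma}u_0^p\leq\int_{\partial\Omega_0}u_0^p
\leq\omega\ell_0^p. \]
The inequalities $t_i\leq F_i^+$ show that $\psi\to0$ pointwise on
$\Sigma\setminus\Omega_0$, and that $\limsup\psi\leq hu_0/p$ everywhere. As
$\psi$ is bounded, H\"older's inequality gives
\[ \limsup2a\leq\frac1{(n-1)\omega}\int_{\Omega_0\cap\Sigma}hu_0
\leq Y_h\ell_0<Y\ell_0. \]
So a sufficiently small $\epsilon$ in the subsequence gives the result.
\end{proof}

\begin{cor}\label{cor:exterior}
We have
\[ c_n\Big(m(g)+\frac12Y(N,g)^2\Big)\geq
\inf_{w\in1+D(N)}\int_N\big(2p|\nabla w|^2+Rw^2\big)\,dV\geq0. \]
\end{cor}
\begin{proof}
For any $Y>Y(N,g)$, Lemma~\ref{lem:horizon} and Theorem~\ref{thm:penrose}
give
\begin{equation}\label{eq:square}
\tfrac12\ell^2\leq m(g)+2a(u)\leq m(g)+Y\ell.
\end{equation}
Hence $m(g)\geq-\frac12Y(N,g)^2$. If $\Sigma$ is empty, we get the same
conclusion by deleting a ball and letting its radius tend to zero.

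The infimum is attained by the solution of $2p\Delta w=Rw$,
$\partial_\nu w=0$, and $0<w\leq1$. The metric $\tilde g=w^{4/(n-2)}g$ is
scalar-flat, and the infimum equals $c_n(m(g)-m(\tilde g))$. By
\eqref{eq:conf} we have $\tilde H_+^q\,d\tilde A=w^qH_+^q\,dA$, so
$Y(N,\tilde g)\leq Y(N,g)$. Now apply the first part to $\tilde g$.
\end{proof}

\section{Enclosing the singular set}\label{sec:enclose}
The following notion deals with the singular set and the other ends of $M$
at the same time.

\begin{defn}
A shield for an exterior region $N_0$ is a finite family of 1-Lipschitz
functions $f_i:M\to\mathbf{R}$ and numbers $0\leq\alpha_i<\beta_i$, such
that $f_i\geq\beta_i$ on $N_0$, and for each $\epsilon>0$ the set
$\{\min_if_i\geq\epsilon\}$ lies in an exterior region. Its size is
\[ \frac{q+1}{\omega}\sum_i
\frac{\Vol\{\alpha_i<f_i<\beta_i\}}{\beta_i^{q+1}-\alpha_i^{q+1}}. \]
We say that $(M,g)$ has negligible boundary if there are shields of
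arbitrarily small size.
\end{defn}

The last property is preserved when $g$ is replaced by a uniformly
equivalent metric.

\begin{lem}\label{lem:shield}
If $\overline M$ is locally compact and $\mu(g)<\mu'<\infty$, then every
exterior region $N_0$ has a shield of size less than $\mu'$.
\end{lem}
\begin{proof}
Let $d=\dist(\cdot,N_0)$. By the Hopf-Rinow theorem for length spaces,
$\{0<d\leq L\}$ is relatively compact in $\overline M$. It has finite
volume, since $\mu(g)<\infty$. Take $f_0=L-d$, $\alpha_0=L-1$ and
$\beta_0=L$. The contribution of $f_0$ to the size is $O(L^{-q})$. Having
fixed a large $L$, decompose $K=Z\cap\{d\leq L\}$ as in \eqref{eq:mu}, with
small radii. Take $f_i=\dist(\cdot,Z_i)$, $\alpha_i=0$ and $\beta_i=r_i$.
\end{proof}

\begin{thm}\label{thm:enclose}
Let $g$ be admissible, and suppose that $N_0$ has a shield of size less than
$\mu'$. Then there is an exterior region $N_1$ with the following property.
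If $g_j$ are the metrics on $N_1$ given by Lemma~\ref{lem:smooth}, then for
all large $j$ there is an exterior region $N$ with $N_0\subset N\subset N_1$
and
\[ \frac12Y(N,g_j)^2\leq\frac{2}{n^2}(\mu')^{\frac n{n-1}}. \]
\end{thm}
\begin{proof}
Since $q/(n-1)=2/n$, we need $\int_{\partial N}H_+^q\leq q^q\omega\mu'$.

\emph{Step 1.} Fix a small $\epsilon$, and let $N_1$ contain
$\{\min f_i\geq\epsilon\}$ in its interior. We work in $(N_1,g_j)$ with $j$
large. Since $g_j\geq(1-o(1))g$, mollifying and rescaling gives smooth
functions $\rho_i$, with 0 as a regular value, such that
\[ |\nabla\rho_i|\leq1,\qquad
|\rho_i+2\epsilon-\min\{f_i,\beta_i\}|<\epsilon. \]
Then $\min\rho_i<0$ on $\partial N_1$, and $\rho_i>\beta_i-3\epsilon$ on
$N_0$. Also $\{\alpha_i<\rho_i<\beta_i-3\epsilon\}$ is contained in
$N_1\cap\{\alpha_i<f_i<\beta_i\}$, whose $g_j$-volume converges to its
$g$-volume. If $\epsilon$ is small, the coarea formula gives regular values
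$s_i\in(\alpha_i,\beta_i-3\epsilon)$ with
\begin{equation}\label{eq:levels}
\sum_is_i^{-q}\,\cH^{n-1}\{\rho_i=s_i\}<\omega\mu'.
\end{equation}

\emph{Step 2.} Fix $i$ and omit it from the notation. Choose
$s^-\in(0,s)$ so small that $\{\rho=s^-\}$ is smooth with $H<q/s^-$. Choose
a regular value $s^+\in(s,\beta-3\epsilon)$ close to $s$. Let $h\leq q/\rho$
be a smooth function on $\{s^-\leq\rho\leq s^+\}$, with $h=q/\rho$ where
$\rho\leq s$, and $h<H$ on $\{\rho=s^+\}$. Minimize
\[ |\partial\Omega|+\int_{\Omega\cap\{\rho<s^+\}}h\qquad\text{over}\qquad
\{\rho\geq s^+\}\subset\Omega\subset\{\rho\geq s^-\}, \]
counting only the perimeter in the interior of $N_1$. Applying (c) of
Section~\ref{sec:gmt} to $\Omega$ and to its complement, we see that in the
interior of $N_1$ the boundary $\partial\Omega$ meets neither obstacle. So
$H=h\leq q/\rho$ at its regular points.

Let $\Omega'=\{\rho\geq s\}$. For almost every $t>0$, compare $\Omega$ with
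the set that agrees with $\Omega'$ on $\{\rho<t\}$ and with $\Omega$
elsewhere. This gives
\[ \begin{aligned}
|\partial\Omega\cap\{\rho<t\}|\leq{}&|\partial\Omega'\cap\{\rho<t\}|
+\int_{\{\rho<t\}}(1_{\Omega'}-1_\Omega)h\\
&+\cH^{n-1}\big((\Omega\triangle\Omega')\cap\{\rho=t\}\big).
\end{aligned} \]
Multiply by $qt^{-q-1}$ and integrate over $t>0$. By the coarea formula the
last term contributes at most $\int_{\Omega\triangle\Omega'}q\rho^{-q-1}$.
On $\Omega\setminus\Omega'$ this cancels the term with $h$, and so
\[ \int_{\partial\Omega}\rho^{-q}\leq s^{-q}\,\cH^{n-1}\{\rho=s\}
+2q\int_{\{s\leq\rho\leq s^+\}}\rho^{-q-1}. \]
Taking each $s_i^+$ close to $s_i$ and using \eqref{eq:levels}, we obtain
sets $\Omega_i$ with
\begin{equation}\label{eq:bubbles}
\sum_i\int_{\partial\Omega_i}(q/\rho_i)^q<q^q\omega\mu'.
\end{equation}

\emph{Step 3.} The set $\Omega=\bigcap\Omega_i$ contains $N_0$ in its
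interior and stays away from $\partial N_1$. It remains to smooth its
boundary. Let $f=\dist(\cdot,N_1\setminus\Omega)$, which is locally
semiconcave where it is positive. For small $t>0$ let
$W=\{t<f<2t\}$, and define
\[ I(\phi)=\int_W\big(\mathrm{tr}_{(\nabla\phi)^\perp}\nabla^2\phi\big)_+^q
\,|\nabla\phi|^{1-q}\,dV, \]
omitting the critical points of $\phi$. For smooth $\phi$ this is the
integral over $s$ of $\int_{W\cap\{\phi=s\}}H_+^q$. For semiconcave $\phi$
we use the Hessian that exists almost everywhere.

A point of $\partial\Omega$ nearest to $x\in W$ is a regular point $y$ of
some $\partial\Omega_i$, by (b) of Section~\ref{sec:gmt}. Almost no $x$ is
a focal point. At the other points, $f$ is touched from above by the smooth
distance from a piece of $\partial\Omega_i$ around $y$. By the Riccati
equation, the level set of this distance has mean curvature at most
$q/\rho_i(y)+Ct$ at $x$, and the normal exponential map has Jacobian at most
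$e^{Ct}$. So by \eqref{eq:bubbles} we can fix a small $t$ with
$I(f)<tq^q\omega\mu'$ and $f>2t$ on $N_0$.

Mollify $f$ near $\overline W$ to get smooth $\phi_k\to f$. The first and
second derivatives converge almost everywhere, and $|\nabla\phi_k|\leq C$,
$\nabla^2\phi_k\leq Cg_j$. To deal with small gradients, fix an embedding
$\iota$ of $N_1$ in a Euclidean space, and consider
$\phi_{k,\xi}=\phi_k+\xi\cdot\iota$ for $|\xi|<\delta$. The integrand of
$I(\phi_{k,\xi})$ is at most $C|\nabla\phi_{k,\xi}|^{1-q}$. For fixed
$\delta$ this is bounded in $L^2(dV\,d\xi)$ uniformly in $k$, since
$\xi\mapsto\nabla(\xi\cdot\iota)$ maps onto each tangent space and
$2(q-1)<n$. Hence the average of $I(\phi_{k,\xi})$ over $\xi$ converges to
that of $I(f+\xi\cdot\iota)$. As $\delta\to0$ the latter tends to $I(f)$,
because $|\nabla f|=1$ almost everywhere.

So there are smooth $\phi$, arbitrarily close to $f$ in $C^0$, with
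$I(\phi)\leq I(f)+o(1)$. By Sard's theorem one of them has a regular level
set, compactly contained in $W$, with $\int H_+^q<q^q\omega\mu'$. Let $N$ be
the component containing $N_0$ of the region bounded by this level set.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
Lemma~\ref{lem:shield}, Theorem~\ref{thm:enclose} and
Corollary~\ref{cor:exterior} together give the following.

\begin{cor}\label{cor:ineq}
The inequality \eqref{eq:main} holds. In addition, every admissible metric
with negligible boundary has non-negative mass.
\end{cor}

From now on $(M,g)$ gives equality in \eqref{eq:main}, and we write
$m=m(g)$. We first rule out edges. Opening an edge at scale $\epsilon$ costs
a power of $\epsilon$, but the curvature that it releases is worth
$1/|\log\epsilon|$.

\begin{lem}\label{lem:noedge}
All the cone angles are equal to $2\pi$.
\end{lem}
\begin{proof}
Otherwise $B<A$ on a closed ball $\Gamma'\subset\Gamma$. Apply
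Lemma~\ref{lem:open} with $\chi=1$ near $\Gamma'$, and fix an exterior
region $N_0$ containing the support of $\chi$. We have
$\cR(g^\epsilon)\geq P$ for a smooth $P\geq0$, compactly supported off
$\Gamma$, which is at least $c\epsilon^{-2}dV$ on
$W_\epsilon=\{y\in\Gamma',\ \epsilon<r<2\epsilon\}$. Outside a compact set
$g^\epsilon=(1+O(\epsilon^\gamma))g$, so
$\mu(g^\epsilon)\leq\mu(g)+C\epsilon^\gamma$.

By Theorem~\ref{thm:enclose} applied to $g^\epsilon$, there are
$N\supset N_0$ and a smooth metric $g'$ on $N$ with $\cR(g')\geq P/2$ and
$m(g')+\frac12Y(N,g')^2\leq C\epsilon^\gamma$. On $N_0$ it is equivalent to
$g$, uniformly in $\epsilon$. Corollary~\ref{cor:exterior} then gives
$v\in D(N_0)$ with
\[ \int_{N_0}|\nabla v|^2+\epsilon^{-2}\int_{W_\epsilon}(1+v)^2
\leq C\epsilon^\gamma. \]
Integrating along the radial segments and using \eqref{eq:sob}, we have
\[ \epsilon^{-2}\int_{W_\epsilon}v^2\leq
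C|\log\epsilon|\int_{N_0}|\nabla v|^2. \]
Since $\Vol W_\epsilon\geq c\epsilon^2$, these imply
$1\leq C\epsilon^\gamma|\log\epsilon|$, which is false for small $\epsilon$.
\end{proof}

By Lemma~\ref{lem:remove} we can now assume that $\Gamma$ is empty. We will
use the standard first variation argument in the following form.

\begin{lem}\label{lem:variation}
Let $(M_j,g_j)$ have metrics of class $\sM$, negligible boundary, and
asymptotically flat ends with uniformly bi-Lipschitz charts at infinity.
Suppose that $\cR(g_j)\geq T_j$, where $T_j$ is supported in
$\mathcal A_{\lambda_j}$, $\lambda_j\to\infty$ and $\|T_j\|\to0$. Then
$\delta_j=c_nm(g_j)-\langle T_j,1\rangle$ satisfies
$\liminf\delta_j\geq0$.

Suppose in addition that $\delta_j\to0$, and that each $M_j$ contains a
coordinate ball $K'$ on which \eqref{eq:poincare} holds uniformly, and on
which $g_j$ converges to a metric $g_\infty$ in some $\|\cdot\|_\gamma$.
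Then in the interior of $K'$ the metric $g_\infty$ is Ricci-flat, and
analytic in harmonic coordinates.
\end{lem}
\begin{proof}
The first claim follows from Lemma~\ref{lem:conformal} and
Corollary~\ref{cor:ineq}. For the second, let $k$ be a smooth symmetric
tensor supported in the interior of $K'$. Apply the same two results to
$g_j+tk$, with $T=T_j+\cR(g_j+tk)-\cR(g_j)$. Letting $j\to\infty$ gives
\[ \langle\cR(g_\infty+tk)-\cR(g_\infty),1\rangle\leq Ct^2 \]
for small $t$ of either sign. So the distributional Einstein tensor of
$g_\infty$ vanishes, and hence so does its Ricci tensor.

Harmonic coordinates for $g_\infty$ are of class $C^{1,\gamma}\cap H^2$. By
approximation, the weak Einstein equation is invariant under such changes of
coordinates. In harmonic coordinates $g_\infty$ is therefore a continuous
$H^1$ solution of an elliptic system with diagonal principal part and
quadratic growth in the gradient. Such solutions are smooth, and $g_\infty$
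is then analytic by DeTurck-Kazdan~\cite{DK81}.
\end{proof}

Note that a flat asymptotically flat end is isometric near infinity to the
complement of a ball in $\mathbf{R}^n$. Indeed $E$ is simply connected, and
its developing map $y$ satisfies $\partial^2y=O(|x|^{-\tau-1})$. So
$\partial y$ converges to an orthogonal matrix, and $y$ is a diffeomorphism
between neighbourhoods of infinity.

In the next proof we double along a non-compact hypersurface, as in
Almaraz-Barbosa-de Lima~\cite{ABL16}.

\begin{lem}\label{lem:zero}
If $m=0$, then $g$ is flat.
\end{lem}
\begin{proof}
Here $\mu(g)=0$. Lemma~\ref{lem:variation}, applied to a constant sequence,
shows that $g$ is Ricci-flat and analytic. So we can assume that $n\geq4$,
and it is enough to show that $g$ is flat on some open set. We can decrease
$\tau$ so that $(n-2)/2<\tau<n-2$. In harmonic coordinates at
infinity~\cite{Bar86}, the Einstein equation gives
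$\partial^k(g-\delta)=O(|x|^{-\tau-k})$ for all $k$.

Write $x=(x',x_n)$, and let $C^{k,\alpha}_\tau$ denote the weighted H\"older
spaces with decay $|x|^{-\tau}$. Since $0<\tau-1<n-3$, the Laplacian on
$\mathbf{R}^{n-1}$ is an isomorphism
$C^{2,\alpha}_{\tau-1}\to C^{0,\alpha}_{\tau+1}$. As $L\to\infty$, the
metrics $g_{ij}(Lx)$ on $\{x_n\geq1/2\}$ tend to $\delta_{ij}$ in every
$C^{k,\alpha}_\tau$. By the implicit function theorem, for a fixed large $L$
there is a minimal graph
\[ S=\{x_n=L+f(x')\}\subset E,\qquad f\in C^{2,\alpha}_{\tau-1}. \]

Let $S_\lambda$ be the graph of $L+\zeta(|x'|/\lambda)f$. It divides
$(M,g_\lambda)$ into two parts. Let $M_\lambda^+$ be the double of the upper
part, and $M_\lambda^-$ the double of the other part. With normal collars
along the seam, both have locally Lipschitz metrics. They are Euclidean near
infinity, so their masses are zero. Straightening $S_\lambda$ gives charts
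outside a fixed ball which are uniformly bi-Lipschitz. The space
$M^+_\lambda$ is complete with one end. The space $M_\lambda^-$ has
negligible boundary: take a small shield for $E$, replace $f_i$ by
$\min\{f_i,\beta_i\}$, and use one copy on each sheet, extended by a constant
to the other.

Let $T_\lambda^\pm$ be the scalar curvature distributions of the doubles.
They are supported in $\mathcal A_\lambda$, where
$R(g_\lambda)=O(\lambda^{-\tau-2})$ and the mean curvature of $S_\lambda$ is
$O(\lambda^{-\tau-1})$. So $\|T_\lambda^\pm\|\to0$. The mean curvature terms
in the two doubles have opposite signs, and so by \eqref{eq:cutoff}
\[ \langle T^+_\lambda,1\rangle+\langle T_\lambda^-,1\rangle
=2\int_MR(g_\lambda)\,dV\to-2c_nm=0. \]
By Lemma~\ref{lem:variation} each term on the left has non-positive upper
limit, so both tend to zero. The second part of that lemma now shows that
the double of the region above $S$, with the metric $g$, is a smooth
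Ricci-flat manifold. It is complete, and its asymptotic volume ratio is 1.
By the Bishop-Gromov theorem it is flat.
\end{proof}

For negative mass we use the conformal doubling of Bunting and
Masood-ul-Alam~\cite{BM87}, as in \cite{Bray01}.

\begin{lem}\label{lem:negative}
If $m<0$, then $g=(1+\frac m2\varrho^{2-n})^{4/(n-2)}g^+$, where $g^+$ is
flat, $\varrho^{n-2}>|m|/2$, and with respect to $g^+$ we have
$|\nabla\varrho|=1$ and $\nabla^2\varrho^2=2g^+$. Near infinity $g^+$ is
Euclidean and $\varrho=|x|$.
\end{lem}
\begin{proof}
Let $Y=\sqrt{2|m|}$. Theorem~\ref{thm:enclose} gives regions $N_j$
exhausting $M$ and smooth metrics $g_j\to g$ on them, with $R(g_j)\geq0$,
$m(g_j)\to m$ and $Y(N_j,g_j)<Y_j$, where $Y_j\to Y$. For large $j$ the
boundary of $N_j$ is non-empty, since $m<0$. Let $u_j$, $\Omega_j$ and
$\ell_j$ be given by Lemma~\ref{lem:horizon}. By \eqref{eq:square},
$(\ell_j-Y_j)^2\leq2m(g_j)+Y_j^2\to0$, and then $a(u_j)\to|m|$.

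By the Harnack inequality and the bounds for capacitary potentials in
\cite{LSW63}, $u_j-1$ is uniformly comparable to $a(u_j)|x|^{2-n}$ near
infinity. So a subsequence converges in $C^1_{loc}(M)$ to a harmonic
function $u>1$, with $u-1$ comparable to $|x|^{2-n}$. We will show that both
of the metrics
\[ g^\pm=\Big(\frac{u\pm1}{2}\Big)^{4/(n-2)}g \]
are Ricci-flat.

Let $1-\phi_j$ be the $g_j$-capacitary potential of $N_j\setminus\Omega_j$.
So $\phi_j$ is harmonic in the interior of $\Omega_j$, vanishes outside it,
and tends to 1 at infinity. Put $w_j^\pm=(u_j\pm\phi_j)/2>0$. The interior
of $\Omega_j$ is connected, since a bounded component could be discarded.
Form $M_j$ by gluing two copies of it along the regular part of
$\partial\Omega_j$, with the metrics $(w_j^\pm)^{4/(n-2)}g_j$, and use the
end of the $+$ sheet. By \eqref{eq:conf} the two mean curvatures add up to a
multiple of $Hu_j+p\,\partial_\nu u_j=0$, so $M_j$ is admissible.

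It also has negligible boundary. Under inversion, the end of the $-$ sheet
is bi-Lipschitz to a punctured ball, and $n>q+1$. The singular set of
$\partial\Omega_j$ can be covered by finitely many $g_j$-balls with
$\sum r_i^{n-q-1}$ arbitrarily small. Constant multiples of the truncated
distances to the puncture and to these balls form a small shield.

By Corollary~\ref{cor:ineq} the mass of $M_j$ is non-negative, that is,
\[ m(g_j)+a(u_j)-\frac1{(n-2)\omega}\int_{N_j}|\nabla\phi_j|^2\geq0. \]
So both this mass and $\int|\nabla\phi_j|^2$ tend to zero. By
\eqref{eq:sob}, $\Vol(N_0\setminus\Omega_j)\to0$ for each exterior region
$N_0$. The density estimates then show that $N_0$ lies in the interior of
$\Omega_j$ for large $j$. Hence $\phi_j\to1$ in $C^1_{loc}$, and the metrics
on the two sheets converge to $g^\pm$.

To apply Lemma~\ref{lem:variation} we need \eqref{eq:poincare} uniformly in
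$j$. On the $+$ sheet it follows from \eqref{eq:sob}. For the $-$ sheet, let
$v\in D(M_j)$, which we may assume to be bounded. The difference $z$ of its
values on the two sheets vanishes on the regular part of $\partial\Omega_j$.
Write $w=w_j^-$, and let $\xi$ be a cutoff vanishing near infinity and near
the singular set. Since $w$ is harmonic, in the metric $g_j$ we have
\[ \int_{\Omega_j}|\nabla(w\xi z)|^2=\int_{\Omega_j}w^2|\nabla(\xi z)|^2. \]
The singular set has zero capacity and $w=O(|x|^{2-n})$, so we can let
$\xi\to1$ with $\int w^2|\nabla\xi|^2\to0$. Using \eqref{eq:sob} on a fixed
region containing $K'$, and $w\leq w_j^+$, we obtain
\[ \int_{K'}w^2z^2\leq C\int_{\Omega_j}w^2|\nabla z|^2
\leq C\|\nabla v\|^2_{L^2(M_j)}. \]
As $w\to(u-1)/2>0$ on $K'$, this gives \eqref{eq:poincare} on the $-$ sheet.
So $g^+$ and $g^-$ are Ricci-flat.

We now work in the metric $g^+$. The function $\theta=(u-1)/(u+1)$ is
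harmonic and non-constant, and $g^-=f^{-2}g^+$ with $f=\theta^{-2/(n-2)}$.
Comparing the Ricci tensors, as in Brinkmann's classical argument, gives
\[ (n-2)f\nabla^2f+\big(f\Delta f-(n-1)|\nabla f|^2\big)g^+=0. \]
Thus $\nabla^2f=\kappa g^+$ and $|\nabla f|^2=2\kappa f$ for a function
$\kappa$. Differentiating the second equation shows that $\kappa$ is a
positive constant. So $\varrho=\sqrt{2f/\kappa}$ satisfies
$|\nabla\varrho|=1$ and $\nabla^2\varrho^2=2g^+$.

Since $\varrho$ is comparable to $|x|$ on $E$, the metric $g^+$ is a cone
near infinity. Its curvature is $o(|x|^{-2})$, so it is flat there, and by
analyticity it is flat everywhere. In Euclidean coordinates on the end we
have $\varrho=|x|$ after a translation. Finally
$g=(1-\theta)^{4/(n-2)}g^+$, where $\theta<1$ is a constant multiple of
$\varrho^{2-n}$. The constant is determined by the mass.
\end{proof}

It remains to pass from these local statements to a global isometry.

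\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:ineq} we only need to treat the case of equality. Let
$\mathbf S$ be $\mathbf{R}^n$ if $m=0$. If $m<0$, let it be the
Schwarzschild space $\{|x|^{n-2}>|m|/2\}$ with the metric
$(1+\frac m2|x|^{2-n})^{4/(n-2)}\delta$. By Lemmas~\ref{lem:zero}
and~\ref{lem:negative}, $M$ is locally isometric to $\mathbf S$, and we can
identify the two near infinity.

We extend this identification along a family of rays, parametrized by a
manifold $\Pi$. If $m<0$, the rays are the radii traversed inwards,
$\Pi=S^{n-1}$, and we map them to integral curves of $-\nabla\varrho$. If
$m=0$, the rays are the lines in a direction $e$, $\Pi=e^\perp$, and we map
each line to the geodesic that initially agrees with it. Following these
curves for as long as they exist defines a map $\Phi:W\to M$ on an open set
$W\subset\mathbf S$. It is a local isometry, by $\nabla^2\varrho^2=2g^+$ in
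the first case and by flatness in the second. We claim that
\begin{equation}\label{eq:shadow}
\cH^{n-1}(\mathbf S\setminus W)=0,
\end{equation}
for a suitable choice of $e$ if $m=0$.

Let $K_k$ be the intersection of $Z$ with the closed ball of radius $k$
about a fixed point. Since $\mu(g)<\infty$ and $3-2/n>2$, we can write
$K_k=\bigcup Z_i$ and choose radii $r_i<1/k$ so that the functions
\[ G_k=\sum_ir_i^{-2}\,1_{\{d_i<r_i\}},\qquad d_i=\dist(\cdot,Z_i), \]
satisfy $\int_MG_k\to0$. If $m<0$, then $\Phi$ is injective, so
$\int_WG_k\circ\Phi\to0$. If $m=0$, the map sending $(x,e)$ to the unit
vector $d\Phi_x(e)$ is injective, and by Liouville's theorem it preserves
measure. So the average of $\int_WG_k\circ\Phi$ over $e$ is at most
$\int_MG_k$. By Fatou's lemma we can fix $e$ such that
$\int_WG_k\circ\Phi\to0$ along a subsequence.

Truncate the rays, at a fixed sphere in $\mathbf S$ if $m<0$, and at a fixed
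hyperplane orthogonal to $e$ if $m=0$. Let $\Pi_0\subset\Pi$ be the compact
set of truncated rays that are not contained in $W$. The image of such a ray
converges to a point of $Z$, which lies in $K_k$ once $k$ is large. For
$y\notin\Pi_0$, let $F_i(y)$ be the supremum of $\zeta(4d_i/r_i)\circ\Phi$
along the truncated ray $y$. Then $F=\max F_i$ equals 1 near $\Pi_0$, and it
extends to a Lipschitz function with compact support in $\Pi$.

We have $|\nabla F_i|\leq C/r_i$, since $\Phi$ is a local isometry. If
$F_i(y)>0$, then the image of the ray reaches $\{d_i<r_i/2\}$, so it has
length at least $r_i/2$ in $\{d_i<r_i\}$. Therefore
\[ \int_\Pi(F+|\nabla F|)\leq\sum_i\frac{C}{r_i}\,\cH^{n-1}\{F_i>0\}
\leq C\int_WG_k\circ\Phi\to0. \]
So $\Pi_0$ has zero $W^{1,1}$-capacity, which means that
$\cH^{n-2}(\Pi_0)=0$ (see \cite[Section 5.6.3]{EG92}). Taking a sequence of
truncations proves \eqref{eq:shadow}.

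By \eqref{eq:shadow}, $W$ meets every connected open set in a connected set,
and its length metric is the restriction of the metric of $\mathbf S$. Hence
$\Phi$ extends to a 1-Lipschitz map
$\overline\Phi:\overline{\mathbf S}\to\overline M$, which agrees with our
identification on a whole neighbourhood of infinity. Let
$W'=\overline\Phi^{-1}(M)$. If $m<0$, this set does not contain the singular
point, because $\varrho^{n-2}>|m|/2$ on $M$. Near a point of $W'$, in flat
coordinates for $g$ or $g^+$, the map $\Phi$ is a single rigid motion by
connectedness. So $\overline\Phi:W'\to M$ is a local isometry. It is proper,
and so it is a covering map. Points far out in $E$ have only one preimage,
so it is an isometry. Passing to completions gives
$\overline M\cong\overline{\mathbf S}$.
\end{proof}

\begin{rem}
In the setting of Theorem~\ref{thm:MS}, the isometry $y:M\to\mathbf{R}^n$
satisfies $\partial_i\partial_jy=\Gamma_{ij}^k\partial_ky$ with bounded
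Christoffel symbols. It is therefore $C^{1,1}$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:piecewise}]
Let $M\subset X$ be as in Lemma~\ref{lem:coords}. Conditions (1) and (2) say
that $\cR(g)\geq0$ off the edges, and (3) is the angle condition. Any two
cells containing a given point of $X$ are joined by a chain of cells, glued
along faces of codimension one through that point. So curves in $X$ can be
pushed into $M$ with an arbitrarily small increase in length. Thus $M$ is
connected and $\overline M=X$, which is locally compact. The
$s$-neighbourhood of a compact subset of $X\setminus M$ has volume $O(s^3)$,
so $\mu(g)=0$. The result follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Appendix - Proof of Lemma~\ref{lem:coords}}
We first construct polar coordinates around each edge in which the metric is
continuous across the adjacent faces. We then extend them by collars.

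\begin{proof}
Let $F$ be an open face of codimension two. The cells containing $F$ form a
cycle $C_1,\ldots,C_k$. Their dihedral angles $\alpha_i:F\to(0,\pi]$ are
smooth, and we write $2\pi\beta=\sum\alpha_i$.

Consider one of these cells, with angle $\alpha$. Regard it as a subset of
$\mathbf{R}^n$, and extend its metric smoothly. For $y\in F$ and
$0\leq\theta\leq\alpha(y)$, let $e(y,\theta)$ be the unit normal to $F$ that
points into the cell at angle $\theta$ from the first of the two adjacent
faces. For small $r\geq0$ we look for a map
\[ \Psi(y,r,\theta)=\exp_y(re(y,\theta))+r^2\Xi(y,r,\theta), \]
with $\Xi$ smooth, such that at $\theta=0$ and $\theta=\alpha(y)$ we have
\begin{equation}\label{eq:sides}
\Psi=\exp^S_y(re),\qquad\partial_\theta\Psi=r\nu.
\end{equation}
Here $S$ is the corresponding face, $\exp^S$ is its intrinsic exponential
map, and $\nu$ is its unit normal in the direction of increasing $\theta$.
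The map $\exp_y(re)$ satisfies \eqref{eq:sides} up to smooth errors that
vanish to second order in $r$. So $\Xi$ can be found by cubic interpolation
in $\theta$.

In geodesic polar coordinates around $F$, the map $\Psi$ is smooth up to
$r=0$. It is the identity there, with invertible differential, and it takes
the two sides to the two faces. Hence it gives coordinates on a
neighbourhood of $F$ in the cell. This neighbourhood may shrink towards
$\partial F$, and we choose the neighbourhoods of different edges to be
disjoint.

On $C_i$ let $\vartheta=(\alpha_1+\cdots+\alpha_{i-1}+\theta)/\beta$. By the
first condition in \eqref{eq:sides}, the coordinates $(y,r,\vartheta)$ agree
along the faces. They identify a neighbourhood of $F$ in $M$ with a
neighbourhood of $F\times\{0\}$ in $F\times\mathbf{R}^2$. By the second
condition, $\partial_\vartheta$ is normal to each face and has length
$\beta r$ from both sides. So the metric is continuous across the faces. In
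each cell
\[ \partial_{y^a}\Psi=\partial_{y^a}+O(r),\qquad
\partial_r\Psi=e+O(r),\qquad
r^{-1}\partial_\vartheta\Psi=\beta\,\partial_\theta e+O(r), \]
with smooth errors. So the frame components of the metric are piecewise
smooth in $(y,r,\vartheta)$ up to $r=0$, where they are those of
$g_F+dr^2+\beta^2r^2d\vartheta^2$. These values are independent of
$\vartheta$, so the components are locally Lipschitz on
$F\times\mathbf{R}^2$. This verifies Definition~\ref{defn:edge} along $F$,
with cone angle $2\pi\beta$.

Finally let $S$ be an open face of codimension one. Choose a smooth positive
function on $S$ which equals $\beta r$ near each of its edges. In each
adjacent cell, multiply the inward unit normal by this function, and extend
the result to a smooth vector field near $S$ that equals
$\pm\partial_\vartheta$ near the edges. The flows of the two fields give a
two-sided collar of $S$, compatible with the coordinates above. In this
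collar the metric is continuous and piecewise smooth, and so it is locally
Lipschitz. These charts and the interiors of the cells give the required
smooth structure.
\end{proof}

\end{document}
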